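\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{enumitem}
\setlist{itemsep=3pt,topsep=5pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MI}{\operatorname{I}}
\newcommand{\emm}{\mathrm e}
\newcommand{\cF}{\mathcal F}
\newcommand{\tv}[1]{\lVert #1\rVert_{\mathrm{TV}}}
\let\eps\varepsilon

\title{Polynomial Populations for Quadratic Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}

\begin{abstract}
We determine when a reversible quadratic dynamical system can be run to equilibrium with a population of polynomial size. Rabinovich, Sinclair and Wigderson (FOCS 1992) proposed these systems as a nonlinear counterpart of Markov chain Monte Carlo. They describe an infinite population whose members mate in random pairs, and sampling from their trajectories is PSPACE-hard. Efficient finite versions have been known only for particular systems. For an arbitrary reversible system, whose set of types may be exponentially large, we show:
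\begin{itemize}
\item If relative entropy decays at rate $\kappa$ in the infinite population, then it decays at the same rate in a population of polynomial size, up to a small error that is uniform in time.
\item Polynomial populations reach equilibrium in polynomial time, from all starts with nearly the right conserved quantities, if and only if the system satisfies a weak inequality about a single mating of two independent samples.
\item Fast convergence of the infinite population does not suffice. There are systems that converge in linear time from every start and whose equilibria are NP-hard to sample.
\end{itemize}
We verify the inequality for the crossover of matchings along alternating paths and cycles, on every bipartite graph and up to inverse-polynomial distance from the boundary of the matching polytope. We also verify it for nonlinear Glauber dynamics whenever ordinary Glauber dynamics mixes rapidly under all external fields.

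The proof never compares the finite and infinite trajectories. We condition on a few individuals, which makes two further individuals almost independent and barely changes the conserved quantities. The inequality for the infinite population then applies to the conditional law.
\end{abstract}

\section{Introduction}\label{sec:intro}

A basic obstacle to using nonlinear dynamics as algorithms is that they are defined for infinite populations. In a quadratic dynamical system, the state is a probability distribution $p$ on a set of types. Two parents are drawn independently from $p$, and a random mating rule turns them into two children. Examples include Boltzmann's equation, recombination in population genetics, and the crossover step of genetic algorithms. Rabinovich, Sinclair and Wigderson~\cite{RSW92} proposed such systems as a way of sampling combinatorial structures. Their main example mates two matchings by exchanging edges along the components on which they disagree.

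A computer can store only finitely many individuals. After a few generations these have common ancestors, and parents are no longer independent. The resulting error can double in each generation, so the standard analysis needs a population that is exponential in the running time. This cannot be repaired in general: Arora, Rabani and Vazirani~\cite{ARV94} proved that sampling from the $t$-th generation is PSPACE-hard.

For sampling, however, only the equilibrium matters. This leaves the finite-population problem: what must be proved about the infinite population in order to conclude that a polynomial population reaches the same equilibrium in polynomial time? It has been solved for classical recombination and for some spin systems with weak interactions, each time by an argument specific to the model.

Our main contribution is an answer for all reversible systems. In brief, the results are as follows.
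\begin{itemize}
\item Exponential decay of relative entropy passes from the infinite population to polynomial populations, with no loss in the rate.
\item A weaker inequality is necessary and sufficient for polynomial convergence. It says that a distribution is close to equilibrium whenever it has nearly the right conserved quantities and one mating is nearly reversible for it.
\item A polynomial bound on the convergence time of the infinite population is not sufficient, even if it holds from every start.
\end{itemize}
The inequality in the second item involves only two independent samples, so it can be checked by studying their disagreements. We do this for bipartite matchings and for spin systems.

We note the limits of these results. The characterisation concerns the natural population process and equilibria whose probabilities are at least $\exp(-\mathrm{poly}(n))$. The distributions in our two applications can also be sampled by first computing their weights with convex optimisation~\cite{SV14}; our theorems show that the mating rule alone reaches them. We have not optimised the polynomials.

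\subsection{Our results}

\subsubsection{Results for general systems}

Let $\Omega$ be a finite set of types, and let $\mu$ be a strictly positive distribution on $\Omega$. A \emph{reversible quadratic system} is a Markov kernel $Q$ on $\Omega^2$ such that
\[
Q(x,y;x',y')=Q(y,x;y',x'),\qquad
\mu(x)\mu(y)Q(x,y;x',y')=\mu(x')\mu(y')Q(x',y';x,y).
\]
We measure its size by $L=\max\{1,\log(1/\min_x\mu(x))\}$. Note that $L\geq\log|\Omega|$.

For a distribution $p$, let $\Phi(p)$ be the first marginal of $(p\otimes p)Q$. The \emph{infinite population} started from $p$ is the solution $(p_t)_{t\geq0}$ of
\[
\tfrac{d}{dt}p_t=\Phi(p_t)-p_t .
\]
The \emph{population of size $N$} started from $p$ consists of individuals $X_1(t),\ldots,X_N(t)$, which at time $0$ are independent samples from $p$. Each unordered pair mates at rate $1/(N-1)$, and is then replaced by children drawn from $Q$. Running it until time $t$ takes $Nt/2$ matings in expectation. We write $F^k_t$ for the law of $(X_1(t),\ldots,X_k(t))$.

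A function $\varphi:\Omega\to\mathbb R$ is an \emph{invariant} if $\varphi(x)+\varphi(y)=\varphi(x')+\varphi(y')$ whenever $Q(x,y;x',y')>0$. Let
\[
d(p,q)=\max\{\E_p\varphi-\E_q\varphi\ :\ \varphi:\Omega\to[0,1]\text{ is an invariant}\}.
\]
This is a pseudometric, and $d(p_t,p)=0$ for all $t$. The \emph{equilibrium} $\bar p$ of $p$ is the distribution $q$ that minimises the relative entropy $\KL(q\Vert\mu)$ subject to $d(q,p)=0$. For $\kappa\in(0,1]$, the system has \emph{entropy decay at rate $\kappa$} if
\begin{equation}\label{eq:decay}
\KL(p_t\Vert\bar p)\leq\emm^{-\kappa t}\,\KL(p\Vert\bar p)\qquad\text{for all $p$ and all $t\geq0$.}
\end{equation}
This is the nonlinear analogue of a modified log-Sobolev inequality, see~\cite{CS18}.

\begin{theorem}\label{thm:decay}
There is an absolute constant $C$ such that the following holds for every reversible quadratic system with entropy decay at rate $\kappa$. Let $k\geq1$, $\eps\in(0,1)$ and $N\geq Ck\big(L/(\kappa\eps)\big)^{11}$. Then, from every initial distribution $p_0$, the population of size $N$ satisfies
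\[
\tfrac1k\,\KL\big(F^k_t\,\Vert\,\bar p_0^{\,\otimes k}\big)\leq\emm^{-\kappa t}\,\KL(p_0\Vert\bar p_0)+\eps\qquad\text{for all }t\geq0 .
\]
\end{theorem}

The bound does not depend on the number of invariants. It also does not require the Markov chain on $\Omega^N$ to mix, or to be irreducible on the level sets of the invariants.

To state the exact criterion, let $P=p\otimes p$ and define the \emph{defect} of $p$ by
\[
D(p)=\frac12\sum_{z,z'\in\Omega^2}\big|P(z)Q(z,z')-P(z')Q(z',z)\big| .
\]
This is the total variation distance between one mating and its time reversal.

\begin{theorem}\label{thm:iff}
Consider a sequence of reversible quadratic systems $(\Omega,Q,\mu)$, indexed by $n\geq2$, with $L\leq n^{O(1)}$. The following are equivalent.
\begin{enumerate}
\item There is a constant $C\geq1$ such that, for all $n$ and $\eps\in(0,1/2)$, there are $N,t\leq R:=(n/\eps)^C$ for which $\tv{F^1_t-\mu}\leq\eps$ from every $p_0$ with $d(p_0,\mu)\leq1/R$.
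\item There is a constant $C\geq1$ such that, for all $n$ and all distributions $p$,
\begin{equation}\label{eq:criterion}
\tv{p-\mu}\leq n^C\big(D(p)+d(p,\mu)\big)^{1/C}.
\end{equation}
\end{enumerate}
If they hold, then for every $k$ and $\eps$ there is $R=(kn/\eps)^{O(1)}$ such that $\tv{F^k_t-\mu^{\otimes k}}\leq\eps$ for all $N,t\geq R$ and all $p_0$ with $d(p_0,\mu)\leq1/R$.
\end{theorem}

For a linear Markov chain, the analogue of~\eqref{eq:criterion} follows from a polynomial mixing time. For quadratic systems it does not.

\begin{theorem}\label{thm:hard}
To each Boolean formula on $n$ variables with at most one satisfying assignment one can associate a reversible quadratic system on $\{0,1\}^n$, with $L=O(n)$ and with matings that run in polynomial time, such that:
\begin{enumerate}
\item From every start, $\tv{p_t-\mu}\leq2^{n+2}\emm^{-t/4}$ for all $t\geq0$.
\item If the formula is satisfiable, there is a start from which $\tv{F^1_t-\mu}\geq\frac12-Nt\,2^{-n}$ for all $N,t$.
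\item Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm samples within TV-distance $1/4$ of $\mu$ for all these systems.
\end{enumerate}
\end{theorem}

We prove Theorems~\ref{thm:decay}, \ref{thm:iff} and~\ref{thm:hard} in Section~\ref{sec:general}.

\subsubsection{Results for bipartite matchings}

Let $G=(V,E)$ be a graph on $n$ vertices, and let $\Omega$ be its set of matchings. The disagreement graph $X\oplus Y$ of two matchings is a disjoint union of paths and cycles. The \emph{matching crossover} chooses one such component $C$ uniformly at random and returns $(X\oplus C,Y\oplus C)$. It does nothing if $X=Y$. This rule uses no weights, and it conserves the frequency of every edge.

\begin{theorem}\label{thm:matchings}
Let $G$ be a bipartite graph on $n$ vertices and let $\delta,\eps\in(0,1/2)$. Let $p_0$ be a distribution on matchings under which every edge is present, and every vertex is unmatched, with probability at least $\delta$. Let $\mu$ be the distribution of maximum entropy with the same edge marginals.

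For every $k\geq1$ there is $R=(kn/(\delta\eps))^{O(1)}$ such that the matching crossover started from $p_0$ satisfies $\tv{F^k_t-\mu^{\otimes k}}\leq\eps$ for all $N,t\geq R$.
\end{theorem}

Since $\delta$ may be much smaller than $1/n$, the theorem covers populations that consist almost entirely of perfect matchings. We do not obtain the corresponding statement for non-bipartite graphs.

\subsubsection{Results for spin systems}

Let $\mu$ be a positive distribution on $\{0,1\}^n$, with $n\geq2$. The \emph{nonlinear Glauber dynamics}, introduced for the Ising model by Caputo and Sinclair~\cite{CS24}, chooses a uniformly random coordinate and proposes to exchange it between the parents $x,y$. It accepts the resulting pair $x',y'$ with probability $\mu(x')\mu(y')/(\mu(x)\mu(y)+\mu(x')\mu(y'))$. A \emph{tilt} of $\mu$ is a distribution proportional to $\mu(x)\prod_i\theta_i^{x_i}$, where all $\theta_i>0$.

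\begin{theorem}\label{thm:spins}
Suppose that flipping one coordinate changes $\mu(x)$ by a factor of at most $\Lambda$, and that ordinary Glauber dynamics has mixing time at most $T\geq1$ for every tilt of $\mu$. Let $p_0$ have the same one-coordinate marginals as $\mu$.

For every $k\geq1$ and $\eps\in(0,1/2)$ there is $R=(kn\Lambda T/\eps)^{O(1)}$ such that nonlinear Glauber dynamics started from $p_0$ satisfies $\tv{F^k_t-\mu^{\otimes k}}\leq\eps$ for all $N,t\geq R$.
\end{theorem}

Here the mixing time is the number of steps needed to reach TV-distance $1/4$ from every state.

\subsection{Previous Work}

Finite versions of quadratic systems have been studied in computer science, population genetics and kinetic theory. The quantitative results that we know of use either the structure of a particular model or stability estimates for its trajectories. Theorems~\ref{thm:decay} and~\ref{thm:iff} need neither.

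\vskip 0.2cm\noindent\textbf{Quadratic systems and crossover.}
Rabinovich, Sinclair and Wigderson~\cite{RSW92} studied the convergence of symmetric quadratic systems and introduced crossover for matchings. The hardness result of Arora, Rabani and Vazirani~\cite{ARV94} concerns the distribution at a prescribed time, whereas Theorem~\ref{thm:hard} concerns the equilibrium of a rapidly converging system. Rabani, Rabinovich and Sinclair~\cite{RRS98} showed that polynomial populations suffice for the recombination of strings, where the equilibrium is a product measure. Caputo and Sinclair~\cite{CS18} formulated the reversible framework used here and proved entropy decay for recombination. Caputo and Parisi~\cite{CP24} analysed the associated particle system.

\vskip 0.2cm\noindent\textbf{Interacting equilibria.}
Caputo and Sinclair~\cite{CS24} proved rapid convergence of nonlinear dynamics for the Ising model at sufficiently high temperature, and derived sampling algorithms from their analysis. Caputo and Morellini~\cite{CM25} obtained entropy decay for nonlinear spin-exchange dynamics. Abbaszadeh Minab, Caputo, Chen, Morellini and Sinclair~\cite{ACCMS26} treated independent sets. The last two papers use estimates for the particle system to prove entropy decay for the nonlinear equation, following the programme of Kac~\cite{Kac56}. Theorem~\ref{thm:decay} goes in the opposite direction, for the marginals of the particle system.

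\vskip 0.2cm\noindent\textbf{Propagation of chaos.}
The work closest in aim is that of Mischler and Mouhot~\cite{MM13}. They deduce estimates for Kac's particle system, uniform in time, from stability properties of the Boltzmann equation. Hierarchies for the relative entropies of marginals were used by Lacker~\cite{Lac23}, and by Lacker and Le Flem~\cite{LL23}, for mean-field diffusions. We also use such a hierarchy. We close it with the pinning lemma of Montanari~\cite{Mon08} and of Raghavendra and Tan~\cite{RT12}, together with a bound on the effect of pinning on the invariants.

\vskip 0.2cm\noindent\textbf{Matchings.}
Our application uses the canonical paths of Jerrum and Sinclair~\cite{JS89}. It also uses an approximate form of a classical fact about the monomer--dimer model on a bipartite graph: unmatched vertices on opposite sides are positively correlated.

\section{Proof Outline/Organization}\label{sec:outline}

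Two members of a finite population can be strongly correlated, so we cannot apply an inequality for independent parents to them directly. Instead, we reveal the types $Z$ of $J-1$ other individuals and let $p_Z$ be the conditional law of one more. The entropy of one individual is at most $L$. Hence, for most values of $J$, a further individual carries little information about it, and two parents are almost independent samples from $p_Z$.

Conditioning creates a second difficulty. The law $p_Z$ need not have the invariants of $p_0$, so it could be heading to a different equilibrium. We rule this out by tracing the invariants back to time $0$, when the individuals were independent. The variable $Z$ has entropy at most $JL$, so it says almost nothing about a typical initial individual once $N\gg JL$. This controls all invariants at once.

We then differentiate the relative entropy of $J$ individuals and average over $J$. The result is Lemma~\ref{lem:main}, which transfers a weak entropy inequality to the finite population. Theorems~\ref{thm:decay} and~\ref{thm:iff} are derived from it in Section~\ref{sec:general}.

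For the applications, in Sections~\ref{sec:matchings} and~\ref{sec:spins}, we start with an arbitrary $p$ of small defect. Exchanging a single edge or spin between two samples shows that $p$ nearly satisfies detailed balance for certain weights, which are read off from $p$ itself. For matchings, we first need to exchange a whole disagreement path to show that these weights are polynomially bounded. A linear mixing estimate then shows that $p$ is close to the Gibbs distribution with these weights, and the invariants show that the latter is close to $\mu$.

\subsection{Preliminaries}

Logarithms are natural. We write $\Ent$ for Shannon entropy and $\MI$ for mutual information. For a distribution $F$ on $\Omega^J$, let $H(F)=\KL(F\Vert\mu^{\otimes J})$. Thus $0\leq H(p)\leq L$ for a distribution $p$ on $\Omega$. We use Pinsker's inequality in the form $\KL(p\Vert q)\geq2\tv{p-q}^2$.

For $s\in(0,1]$, let $\Phi_s(p)=(1-s)p+s\Phi(p)$. Both marginals of $(p\otimes p)Q$ equal $\Phi(p)$, and $Q$ preserves $\mu\otimes\mu$. So $2H(\Phi(p))\leq H((p\otimes p)Q)\leq2H(p)$, and by convexity
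\begin{equation}\label{eq:Htheorem}
H(\Phi_s(p))\leq H(p).
\end{equation}
Since $\Phi$ preserves the invariants and $H$ is strictly convex, it follows that $\Phi(\bar p)=\bar p$. Csisz\'ar's identity for entropy minimisation under linear constraints~\cite{Csi75} gives
\begin{equation}\label{eq:pythagoras}
H(q)=\KL(q\Vert\bar p)+H(\bar p)\qquad\text{whenever }d(q,p)=0 .
\end{equation}
The map $\Phi$ is $2$-Lipschitz in total variation. Gr\"onwall's inequality, applied to the identity $\emm^tp_t=p+\int_0^t\emm^r\Phi(p_r)\,dr$, therefore gives
\begin{equation}\label{eq:gronwall}
\tv{p_t-q_t}\leq\emm^t\,\tv{p-q}.
\end{equation}
The next two lemmas are routine, and we prove them in Appendix~\ref{sec:remaining}. Set $\omega(u)=5Lu^{3/4}$.

\begin{lemma}\label{lem:continuity}
For distributions $p,q$ on $\Omega$, we have $|H(p)-H(q)|\leq\omega(\tv{p-q})$.
\end{lemma}

\begin{lemma}\label{lem:drop}
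For every distribution $p$ on $\Omega$, we have $H(\Phi_{1/2}(p))\leq H(p)-D(p)^2/16$.
\end{lemma}

\section{Proofs for General Systems}\label{sec:general}

\subsection{From a weak entropy inequality to finite populations}

The main step is the following lemma.

\begin{lemma}\label{lem:main}
Let $\kappa,s,\eta\in(0,1]$ and $b\geq0$. Suppose that
\begin{equation}\label{eq:weak}
H(\Phi_s(p))\leq(1-\kappa s)H(p)+\kappa s\,b\qquad\text{for all $p$ with }d(p,p_0)\leq\eta .
\end{equation}
Let $k\leq m\leq N/2$ be positive integers. Then the population of size $N$ started from $p_0$ satisfies, for all $t\geq0$,
\[
\frac1kH(F^k_t)\leq\emm^{-\kappa t}H(p_0)+(1-\emm^{-\kappa t})\,b+\rho,
\qquad\text{where }\ 
\rho=\frac{5L}{\kappa s^{1/4}}\Big(\frac Lm\Big)^{3/8}+\frac{5L}{\eta}\sqrt{\frac{mL}{N}} .
\]
\end{lemma}

For a time $t$ and an integer $1\leq J<N$, let $Z=(X_2(t),\ldots,X_J(t))$. Let $p_Z$ be the conditional law of $X_1(t)$ given $Z$, and let $r_Z$ be the conditional law of $(X_1(t),X_{J+1}(t))$. The population is exchangeable, so both marginals of $r_Z$ equal $p_Z$. Define the random variable
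\[
U_J=\tv{r_Z-p_Z\otimes p_Z}.
\]
We need two facts about this conditioning. The first is the pinning lemma~\cite{Mon08,RT12}.

\begin{lemma}\label{lem:pinning}
The following hold at every time $t$.
\begin{enumerate}
\item The parents are almost independent: $\sum_{J=1}^{N-1}\E[U_J^2]\leq L/2$.
\item The invariants are almost unchanged: $\E[d(p_Z,p_0)]\leq2\sqrt{JL/N}$ for each $1\leq J<N$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $h_J=H(F^J_t)/J$ and $a_J=\E[H(p_Z)]$. By convexity, $a_J$ is nondecreasing in $J$. By the chain rule and exchangeability, $Jh_J=a_1+\cdots+a_J$. Hence
\begin{equation}\label{eq:monotone}
h_1\leq h_2\leq\cdots\qquad\text{and}\qquad h_J\leq a_J\leq L .
\end{equation}

Fix $J$ with $m\leq J<2m$, and write $F=F^J_t$. For $i\leq J$, let $G_i$ be the law of the first $J$ individuals just after a mating between $i$ and $J+1$ at time $t$. Let $Q_{ij}$ denote $Q$ acting on the coordinates $i,j$. By exchangeability,
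\[
\frac{d}{dt}F=\frac1{N-1}\sum_{i<j\leq J}(FQ_{ij}-F)+\frac{N-J}{N-1}\sum_{i\leq J}(G_i-F).
\]
For $t>0$, the support of $F^N_t$ is the set of reachable states. This set does not depend on $t$ and is closed under matings. So $FQ_{ij}$ and $G_i$ are supported within the support of $F$, and $h_J$ is differentiable on $(0,\infty)$. It is also continuous at $0$.

For any distribution $G$ supported within the support of $F$, convexity of $H$ gives
\[
\sum_x\big(G(x)-F(x)\big)\log\frac{F(x)}{\mu^{\otimes J}(x)}\leq\frac{H((1-s)F+sG)-H(F)}{s}.
\]
For $G=FQ_{ij}$ the right-hand side is at most $0$, because $Q_{ij}$ preserves $\mu^{\otimes J}$. The $J$ terms with $G=G_i$ are equal by symmetry. Moreover, $F$ and $G_1$ have the same marginal on the coordinates $2,\ldots,J$. Given these coordinates, the first coordinate has law $p_Z$ under $F$. Under $G_1$ its law is $g_Z$, the first marginal of $r_ZQ$. The chain rule therefore yields
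\begin{equation}\label{eq:derivative}
\frac{d}{dt}h_J\leq\frac{N-J}{N-1}\cdot\frac1s\,\E\big[H\big((1-s)p_Z+sg_Z\big)-H(p_Z)\big].
\end{equation}

We now replace the parents by independent ones. We have $\tv{g_Z-\Phi(p_Z)}\leq U_J$, so by Lemma~\ref{lem:continuity},
\[
H\big((1-s)p_Z+sg_Z\big)\leq H(\Phi_s(p_Z))+5L(sU_J)^{3/4}.
\]
If $d(p_Z,p_0)\leq\eta$, we bound $H(\Phi_s(p_Z))$ by~\eqref{eq:weak}. Otherwise, \eqref{eq:Htheorem} bounds it by $(1-\kappa s)H(p_Z)+\kappa sL$. By Lemma~\ref{lem:pinning} and Markov's inequality, the second case has probability at most $3\eta^{-1}\sqrt{mL/N}$.

The factor $(N-J)/(N-1)$ in~\eqref{eq:derivative} lies between $1-2m/N$ and $1$, and $2m/N\leq2\eta^{-1}\sqrt{mL/N}$. Using also~\eqref{eq:monotone}, we obtain
\[
\frac{d}{dt}h_J\leq-\kappa h_J+\kappa b+\frac{5\kappa L}{\eta}\sqrt{\frac{mL}{N}}+\frac{5L}{s^{1/4}}\,\E\big[U_J^{3/4}\big].
\]
Let $\Psi(t)$ be the average of $h_J$ over $m\leq J<2m$. By Lemma~\ref{lem:pinning} and Jensen's inequality, the corresponding average of $\E[U_J^{3/4}]$ is at most $(L/m)^{3/8}$. Thus
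\[
\Psi'(t)\leq-\kappa\big(\Psi(t)-b-\rho\big).
\]
The lemma follows by integration, since $\Psi(0)=H(p_0)$ and $h_k\leq\Psi(t)$ by~\eqref{eq:monotone}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pinning}]
Write $X_i=X_i(t)$. By Pinsker's inequality,
\[
2\,\E[U_J^2]\leq\MI(X_1;X_{J+1}\mid Z)=\Ent(X_1\mid X_2,\ldots,X_J)-\Ent(X_1\mid X_2,\ldots,X_{J+1}).
\]
The sum over $J$ telescopes and is at most $\Ent(X_1)\leq L$. This proves the first item.

For the second item, choose for each value $z$ of $Z$ an invariant $\varphi_z:\Omega\to[0,1]$ that attains the maximum in $d(p_z,p_0)$. Let $Y\sim p_0$ be independent of the population. Then
\[
\E[d(p_Z,p_0)]=\E[\varphi_Z(X_1)]-\E[\varphi_Z(Y)] .
\]
By exchangeability, $\E[\varphi_Z(X_i)]$ is the same for all $i\notin\{2,\ldots,J\}$. Along every trajectory, the population sum of every invariant is constant. This applies in particular to the random invariant $\varphi_Z$, so
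\[
\E[\varphi_Z(X_1)]\leq\frac JN+\frac1N\sum_{i=1}^N\E[\varphi_Z(X_i)]=\frac JN+\frac1N\sum_{i=1}^N\E[\varphi_Z(X_i(0))].
\]
Pinsker's inequality gives $\E[\varphi_Z(X_i(0))]\leq\E[\varphi_Z(Y)]+\sqrt{\MI(X_i(0);Z)/2}$. The initial individuals are independent, and hence
\[
\sum_{i=1}^N\MI(X_i(0);Z)\leq\MI(X_1(0),\ldots,X_N(0);Z)\leq\Ent(Z)\leq JL .
\]
By Cauchy--Schwarz, $\E[d(p_Z,p_0)]\leq J/N+\sqrt{JL/(2N)}\leq2\sqrt{JL/N}$.
\end{proof}

\subsection{Proof of entropy decay in finite populations}

Hypothesis~\eqref{eq:decay} compares each $p$ with its own equilibrium. To use it in Lemma~\ref{lem:main}, we need the entropy of the equilibrium to depend continuously on the invariants. This follows from the hypothesis itself.

\begin{lemma}\label{lem:equilibria}
If the system has entropy decay at rate $\kappa$, then $H(\bar p)\leq H(\bar q)+42L\,d(p,q)^{3/4}/\kappa$ for all distributions $p,q$.
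\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Set $a=\kappa\eps/(60L)$, $s=a^2$ and $\eta=a^{4/3}$. Consider any $p$ with $d(p,p_0)\leq\eta$, and let $(q_r)_{r\geq0}$ be the infinite population started from $p$. We have $\tv{q_r-p}\leq r$, and the map $q\mapsto\Phi(q)-q$ is $3$-Lipschitz. Integrating over $r\in[0,s]$ gives $\tv{q_s-\Phi_s(p)}\leq\frac32s^2$. By Lemma~\ref{lem:continuity}, \eqref{eq:decay} and~\eqref{eq:pythagoras},
\begin{align*}
H(\Phi_s(p))&\leq\emm^{-\kappa s}H(p)+(1-\emm^{-\kappa s})H(\bar p)+7Ls^{3/2}\\
&\leq(1-\kappa s)H(p)+\kappa sH(\bar p)+8Ls^{3/2}.
\end{align*}
By Lemma~\ref{lem:equilibria}, condition~\eqref{eq:weak} therefore holds with $b=H(\bar p_0)+50La/\kappa$.

Take $m=\max\{k,\lceil La^{-4}\rceil\}$. For a sufficiently large constant $C$, the assumption on $N$ gives $N\geq2mL/(a\eta)^2$. Then $\rho\leq10La/\kappa$, and Lemma~\ref{lem:main} yields
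\[
\frac1kH(F^k_t)-H(\bar p_0)\leq\emm^{-\kappa t}\big(H(p_0)-H(\bar p_0)\big)+\eps .
\]
By~\eqref{eq:pythagoras}, the difference on the right is $\KL(p_0\Vert\bar p_0)$. Exchangeability and conservation of the invariants give $d(F^1_t,p_0)=0$. So~\eqref{eq:pythagoras} also shows that $\log(\bar p_0/\mu)$ has mean $H(\bar p_0)$ under $F^1_t$. The left-hand side thus equals $\frac1k\KL(F^k_t\Vert\bar p_0^{\,\otimes k})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equilibria}]
Let $u=d(p,q)=d(\bar p,\bar q)$. On the space of invariants with the supremum norm, the functional $\varphi\mapsto\E_{\bar p}\varphi-\E_{\bar q}\varphi$ has norm $2u$ and vanishes on constants. By the Hahn--Banach theorem it is represented by a signed measure $\sigma^+-\sigma^-$, where $\sigma^+$ and $\sigma^-$ are nonnegative and have mass $u$ each. The distributions
\[
r=\frac{\bar p+\sigma^-}{1+u}\qquad\text{and}\qquad r'=\frac{\bar q+\sigma^+}{1+u}
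\]
satisfy $d(r,r')=0$, $\tv{r-\bar p}\leq u$ and $\tv{r'-\bar q}\leq u$. By Lemma~\ref{lem:continuity},
\[
H(\bar p)\leq H(r)+\omega(u)\qquad\text{and}\qquad H(\bar r)\leq H(r')\leq H(\bar q)+\omega(u).
\]
It remains to compare $H(r)$ and $H(\bar r)$. Let $r_1$ be the infinite population at time $1$ started from $r$. Since $\bar p$ is a fixed point, \eqref{eq:gronwall} gives $\tv{r_1-\bar p}\leq\emm u$. By~\eqref{eq:decay} and~\eqref{eq:pythagoras},
\[
\frac\kappa2\big(H(r)-H(\bar r)\big)\leq(1-\emm^{-\kappa})\big(H(r)-H(\bar r)\big)\leq H(r)-H(r_1)\leq\omega(u)+\omega(\emm u).
\]
Adding the three bounds gives $H(\bar p)-H(\bar q)\leq(4+2\emm^{3/4})\,\omega(u)/\kappa\leq42Lu^{3/4}/\kappa$.
\end{proof}

\subsection{Proof of the characterisation}

We state the sufficiency of the criterion separately, in the form that the applications use.

\begin{lemma}\label{lem:sufficient}
There is an absolute constant $C$ such that the following holds. Let $B\geq1$ and $c\in(0,1]$, and suppose that $\tv{p-\mu}\leq B(D(p)+d(p,\mu))^c$ for all $p$. Let $k\geq1$, $\eps\in(0,1)$ and $R=(2kBL/\eps)^{C/c}$. Then $\tv{F^k_t-\mu^{\otimes k}}\leq\eps$ whenever $N,t\geq R$ and $d(p_0,\mu)\leq1/R$.
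\end{lemma}

\begin{proof}
Set
\[
a=\frac{\eps^2}{10kL},\qquad\eta=\frac13\Big(\frac{a^{4/3}}{B}\Big)^{1/c},\qquad\kappa=\frac{\eta^2}{16L},\qquad s=\frac12,\qquad b=5La .
\]
For large $C$ we have $d(p_0,\mu)\leq\eta$. We check~\eqref{eq:weak} for a distribution $p$ with $d(p,p_0)\leq\eta$. If $D(p)>\eta$, then Lemma~\ref{lem:drop} gives $H(\Phi_s(p))\leq H(p)-\kappa L\leq(1-\kappa s)H(p)$. If $D(p)\leq\eta$, then $\tv{p-\mu}\leq B(3\eta)^c=a^{4/3}$. In this case $H(p)\leq b$ by Lemma~\ref{lem:continuity}, and~\eqref{eq:weak} follows from~\eqref{eq:Htheorem}.

Take $m=\max\{k,\lceil L(2/(\kappa a))^{8/3}\rceil\}$. For large $C$ we have $N\geq2mL/(a\eta)^2$ and $\emm^{-\kappa t}\leq a$. Then $\rho\leq10La$, and Lemma~\ref{lem:main} gives $H(F^k_t)\leq16kLa\leq2\eps^2$. Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
By Lemma~\ref{lem:sufficient}, Item~2 implies the final assertion, and hence Item~1.

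Assume Item~1 with constant $C$. Let $p$ be any distribution, and start the population from $p$. One mating changes $p^{\otimes N}$ by $\tv{(p\otimes p)Q-p\otimes p}\leq D(p)$ in total variation. Markov kernels contract this distance, so $j$ matings change it by at most $jD(p)$. Averaging over the number of matings gives
\[
\tv{F^1_t-p}\leq\tfrac12Nt\,D(p).
\]
Take any $\xi>D(p)+d(p,\mu)$ and set $\eps=(n^{2C}\xi)^{1/(2C+1)}$, so that $\xi=\eps/R^2$ for $R=(n/\eps)^C$. If $\eps<1/2$, then $d(p,\mu)\leq1/R$, and the values $N,t$ from Item~1 give $\tv{p-\mu}\leq\eps+R^2\xi=2\eps$. If $\eps\geq1/2$, this bound is trivial. Letting $\xi$ decrease to $D(p)+d(p,\mu)$ proves Item~2 with constant $2C+1$.
\end{proof}

\subsection{Fast convergence does not suffice}

In the following system the satisfying assignment appears at an exponentially small rate and then copies itself. An infinite population amplifies it in linear time, whereas a small population never sees it.

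\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $M=2^n$. Let $\mu$ be proportional to $M$ on the satisfying assignment $x^*$, if it exists, and to $1$ on every other assignment. A mating chooses one parent $x$ uniformly and leaves the other parent $y$ unchanged. It applies one of the following rules to $x$, each with probability $1/2$.
\begin{itemize}
\item If $x$ is not satisfying, replace it by a uniform assignment. If $x$ is satisfying, do so with probability $1/M$.
\item If $y$ is not satisfying, do nothing. Otherwise, replace $x$ by $y$ if $x\neq y$, and by a uniform assignment if $x=y$.
\end{itemize}
For each fixed $y$, both rules are reversible with respect to $\mu$. So this is a reversible quadratic system, and $L=O(n)$. An individual is updated by each rule at rate $1/4$.

If the formula is unsatisfiable, then $\tv{p_t-\mu}\leq\emm^{-t/4}$. Otherwise, let $u=p_t(x^*)$ and $u_*=\mu(x^*)=M/(2M-1)$. Then
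\[
\frac{du}{dt}=\frac14\Big(u+\frac1M\Big)\Big(1-u-u\,\frac{M-1}{M}\Big)=\frac{v(v_*-v)}{4u_*},
\qquad\text{where }v=u+\frac1M,\quad v_*=u_*+\frac1M .
\]
It follows that $1/v-1/v_*$ decays exponentially at rate $v_*/(4u_*)\geq1/4$. Since $v,v_*\in[1/M,3/2]$, we get $|u-u_*|\leq\frac94M\emm^{-t/4}$. All assignments other than $x^*$ receive the same inflow and lose mass at rate $(1+u)/4$. Their deviations from their common average therefore decay at rate at least $1/4$. Hence $\tv{p_t-\mu}\leq|u-u_*|+\emm^{-t/4}$, which proves Item~1.

For Item~2, start from a point mass on an assignment other than $x^*$. Until $x^*$ appears, each mating creates it with probability at most $1/M$. So $F^1_t(x^*)\leq Nt/M$, while $\mu(x^*)>1/2$.

A sampler as in Item~3 would output $x^*$ with probability at least $1/4$ whenever it exists. This would distinguish, with one-sided error, formulas with one satisfying assignment from formulas with none. By the theorem of Valiant and Vazirani~\cite{VV86}, this implies $\mathrm{NP}=\mathrm{RP}$.
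\end{proof}

\section{Proof for Bipartite Matchings}\label{sec:matchings}

In this section we prove Theorem~\ref{thm:matchings}. The edge marginals of $p_0$ lie in the interior of the bipartite matching polytope. So $\mu$ is a monomer--dimer distribution: $\mu(M)\propto\prod_{e\in M}\lambda_e$ for some positive activities $\lambda_e$. The crossover kernel is a symmetric matrix and preserves $\mu(X)\mu(Y)$, so the system is reversible.

The indicator that an edge is present, and the indicator that a vertex is unmatched, are invariants. Conversely, mating $M+e$ with the empty matching shows that every invariant satisfies $\varphi(M+e)-\varphi(M)=\varphi(\{e\})-\varphi(\emptyset)$. So all invariants are affine in the edge indicators, and $d(p_0,\mu)=0$.

For an edge $e$, let $\cF_e$ be the set of matchings in which both endpoints of $e$ are unmatched. Set $\Lambda=16/\delta^2$. The first lemma reads activities off any distribution of small defect.

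\begin{lemma}\label{lem:activities}
Let $p$ be a distribution with $\xi:=D(p)+d(p,\mu)\leq\delta^2/(16n)$. For every edge $e$, the ratio $\lambda'_e=\Pr_p[e\in M]/p(\cF_e)$ lies in $[1/\Lambda,\Lambda]$, and
\[
\sum_{M\in\cF_e}\big|p(M+e)-\lambda'_e\,p(M)\big|\leq2n\Lambda\xi .
\]
\end{lemma}

The second lemma is the canonical-path bound of Jerrum and Sinclair~\cite{JS89}, in an $L^1$ form. We include its proof in Appendix~\ref{sec:remaining}.

\begin{lemma}\label{lem:paths}
Let $\nu$ be a monomer--dimer distribution with activities $\lambda'_e\in[1/\Lambda,\Lambda]$. Then every distribution $p$ on matchings satisfies
\[
2\tv{p-\nu}\leq(|E|+1)^6\Lambda^5\sum_{e\in E}\sum_{M\in\cF_e}\big|p(M+e)-\lambda'_e\,p(M)\big| .
\]
\end{lemma}

The third lemma will also be used for spin systems.

\begin{lemma}\label{lem:tilt}
Suppose that $\Omega\subseteq\{0,1\}^r$ and that the coordinates are invariants. Let $\nu(x)\propto\mu(x)\prod_i\theta_i^{x_i}$, where $|\log\theta_i|\leq\ell$ for all $i$. Then, for every $p$,
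\[
\tv{p-\mu}\leq\tv{p-\nu}+\tfrac12\sqrt{r\ell\,\big(\tv{p-\nu}+d(p,\mu)\big)} .
\]
\end{lemma}

\begin{proof}
By Pinsker's inequality,
\[
4\tv{\nu-\mu}^2\leq\KL(\nu\Vert\mu)+\KL(\mu\Vert\nu)=\sum_i(\E_\nu x_i-\E_\mu x_i)\log\theta_i .
\]
Each difference of means is at most $\tv{p-\nu}+d(p,\mu)$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
Lemma~\ref{lem:activities} with $p=\mu$ shows that $\lambda_e\in[1/\Lambda,\Lambda]$ for all $e$. There are at most $n^n$ matchings, so $L\leq n\log(n\Lambda)$.

Let $K=n^{15}\Lambda^6$. We claim that $\tv{p-\mu}\leq2K\sqrt\xi$ for every $p$, where $\xi=D(p)+d(p,\mu)$. This is trivial if $\xi>\delta^2/(16n)$. Otherwise, let $\nu$ be the monomer--dimer distribution with the activities $\lambda'_e$ of Lemma~\ref{lem:activities}. Since $|E|+1\leq n^2$, Lemma~\ref{lem:paths} gives $\tv{p-\nu}\leq K\xi$. Lemma~\ref{lem:tilt}, with $r=|E|$ and $\ell=2\log\Lambda$, then gives
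\[
\tv{p-\mu}\leq K\xi+\sqrt{|E|K\xi\log\Lambda}\leq2K\sqrt\xi .
\]
The theorem follows from Lemma~\ref{lem:sufficient} with $B=2K$ and $c=1/2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:activities}]
Let $P=p\otimes p$ and $e=\{u,v\}$. Let $T_u$ be the involution on pairs $(X,Y)$ that exchanges the component of $X\oplus Y$ containing $u$; it fixes the pair if there is no such component. If $T_uz\neq z$, then $Q(z,T_uz)=Q(T_uz,z)\geq1/n$. Hence
\begin{equation}\label{eq:switch}
\sum_{z}|P(z)-P(T_uz)|\leq2nD(p)\leq2n\xi .
\end{equation}

We first bound $f=p(\cF_e)$ from below. Under $p$, every vertex is unmatched with probability at least $\delta-\xi\geq\delta/2$. So, for $(X,Y)\sim P$, the event that $u$ is unmatched in $X$ and $v$ is unmatched in $Y$ has probability at least $\delta^2/4$. The part of this event on which $X\in\cF_e$ or $Y\in\cF_e$ has probability at most $2f$. Let $\mathcal A$ be the remaining part.

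On $\mathcal A$, the vertex $u$ is matched only in $Y$ and the vertex $v$ only in $X$. The component of $u$ is a path that starts with an edge of $Y$. If it contained $v$, it would end at $v$ with an edge of $X$, and so it would have even length. This is impossible, because $u$ and $v$ lie on opposite sides of $G$. Exchanging this path therefore leaves both $u$ and $v$ unmatched in the second matching. Thus $P(T_u\mathcal A)\leq f$, and~\eqref{eq:switch} gives $P(\mathcal A)\leq f+n\xi$. Altogether,
\[
\delta^2/4\leq3f+n\xi\leq3f+\delta^2/16,
\]
so $f\geq1/\Lambda$. Since $\Pr_p[e\in M]\geq\delta/2\geq1/\Lambda$, we obtain $\lambda'_e\in[1/\Lambda,\Lambda]$.

For $M,M'\in\cF_e$, the edge $e$ is a component of $(M+e)\oplus M'$, and $T_u(M+e,M')=(M,M'+e)$. By~\eqref{eq:switch},
\[
\sum_{M,M'\in\cF_e}\big|p(M+e)p(M')-p(M)p(M'+e)\big|\leq2n\xi .
\]
Moving the sum over $M'$ inside the absolute value and dividing by $f$ finishes the proof.
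\end{proof}

\section{Proof for Spin Systems}\label{sec:spins}

The argument follows the previous section. It is shorter because every spin can always be flipped.

\begin{proof}[Proof of Theorem~\ref{thm:spins}]
For $x$ with $x_i=0$, let $x^i$ be obtained by setting the $i$-th coordinate to $1$, and let $r_i(x)=\mu(x^i)/\mu(x)\in[1/\Lambda,\Lambda]$. For a given $i$, all sums below range over configurations whose $i$-th coordinate is $0$.

A function is an invariant exactly when $\varphi(x^i)-\varphi(x)$ does not depend on $x$, that is, when it is affine. So $d(p_0,\mu)=0$. Also $L\leq n\log(2\Lambda)$, and under $\mu$ each coordinate takes each value with probability at least $1/(2\Lambda)$.

Let $K=16\Lambda^3T$. We claim that $\tv{p-\mu}\leq2K\sqrt{n\xi}$ for every $p$, where $\xi=D(p)+d(p,\mu)$. We may assume that $\xi\leq1/(4\Lambda)$. The pair $(x^i,y)$ moves to $(x,y^i)$ with probability $\frac1n\,r_i(y)/(r_i(x)+r_i(y))$. By the definition of the defect,
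\begin{equation}\label{eq:spin}
\sum_i\sum_{x,y}\big|p(x^i)p(y)r_i(y)-p(x)r_i(x)p(y^i)\big|\leq2\Lambda n\xi .
\end{equation}
Put $A_i=\sum_yp(y)r_i(y)$ and $\theta_i=A_i^{-1}\sum_yp(y^i)$. Under $p$, each coordinate takes each value with probability at least $1/(4\Lambda)$. Hence $A_i\in[1/(4\Lambda^2),\Lambda]$ and $\theta_i\in[1/(4\Lambda^2),4\Lambda^2]$. Moving the sum over $y$ inside the absolute value in~\eqref{eq:spin} and dividing by $A_i$ gives
\[
\sum_i\sum_x\big|p(x^i)-\theta_ir_i(x)p(x)\big|\leq8\Lambda^3n\xi .
\]

Let $\nu$ be the tilt of $\mu$ by $(\theta_i)$, and let $W$ be its Glauber transition matrix. In one step of $W$ from $p$, the net flow between $x$ and $x^i$ is at most $\frac1n|p(x^i)-\theta_ir_i(x)p(x)|$. So $\tv{pW-p}\leq8\Lambda^3\xi$. The matrix $W^T$ contracts total variation by a factor of $2$, and therefore
\[
\tv{p-\nu}\leq\tv{p-pW^T}+\tfrac12\tv{p-\nu}\leq8\Lambda^3T\xi+\tfrac12\tv{p-\nu}.
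\]
Thus $\tv{p-\nu}\leq K\xi$. Lemma~\ref{lem:tilt}, with $r=n$ and $\ell=\log(4\Lambda^2)\leq K$, proves the claim. The theorem follows from Lemma~\ref{lem:sufficient}.
\end{proof}

\appendix
\section{Remaining Proofs}\label{sec:remaining}

\begin{proof}[Proof of Lemma~\ref{lem:continuity}]
Let $u=\tv{p-q}>0$, and write $H(p)=\E_p\log(1/\mu)-\Ent(p)$. The function $\log(1/\mu)$ takes values in $[0,L]$, so its means under $p$ and $q$ differ by at most $uL$. Fano's inequality, applied to an optimal coupling of $p$ and $q$, gives $|\Ent(p)-\Ent(q)|\leq uL+u\log(\emm/u)$. Since $u\log(1/u)\leq(4/\emm)u^{3/4}$ and $L\geq1$, the total is at most $5Lu^{3/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drop}]
Let $P=p\otimes p$, let $K=(\mathrm{Id}+Q)/2$, and let $\Delta=H(P)-H(PK)$. Both marginals of $PK$ equal $\Phi_{1/2}(p)$, so $H(p)-H(\Phi_{1/2}(p))\geq\Delta/2$. It suffices to show that $\Delta\geq D(p)^2/8$.

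Since $H(PQ)\leq H(P)$ and $PK$ is the midpoint of $P$ and $PQ$,
\[
\Delta\geq\tfrac12H(P)+\tfrac12H(PQ)-H(PK)=\tfrac12\KL(P\Vert PK)+\tfrac12\KL(PQ\Vert PK)\geq2\tv{P-PK}^2 .
\]
Next consider the three distributions
\[
A(z,z')=P(z)K(z,z'),\qquad A'(z,z')=(PK)(z')K(z',z),\qquad A''(z,z')=P(z')K(z',z).
\]
Reversibility of $K$ gives $\KL(A\Vert A')=\Delta$, and so $\tv{A-A'}\leq\sqrt{\Delta/2}$. Also $\tv{A'-A''}=\tv{PK-P}\leq\sqrt{\Delta/2}$. Hence $D(p)/2=\tv{A-A''}\leq\sqrt{2\Delta}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
Let $I,J$ be independent samples from $\nu$, and let $g=p/\nu$. Then $2\tv{p-\nu}=\E|g(I)-1|\leq\E|g(I)-g(J)|$.

List the edges of $I\oplus J$ as $e_1,\ldots,e_r$, component by component and consecutively along each component, by a rule that depends only on the set $I\oplus J$. We move from $I$ to $J$ as follows. At stage $i$, if $e_i\in I$, delete it if it is still present. If $e_i\in J$, delete the present edges that meet it, one at a time, and then insert it. Each edge changes at most once.

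We bound the probability that this path visits a given matching $A$. For $0\leq i\leq r$, let $E_i=\{e_1,\ldots,e_i\}$, $S_i=I\oplus E_i$ and $S'_i=J\oplus E_i$. At most two edges $e_j$ with $j>i$ meet $E_i$: the edge $e_{i+1}$, and the last edge of the current component if that component is a cycle. So, if the path visits $A$, there is an $i$ with $A\subseteq S_i$ and $|S_i\setminus A|\leq3$. For the same reason, deleting at most two edges from $S'_i$ gives a matching $A'$. The pairs $(I,J)$ and $(S_i,S'_i)$ have the same multiset of edges, and hence
\[
\nu(I)\nu(J)\leq\Lambda^5\nu(A)\nu(A').
\]
Given $A$ and $A'$, there are at most $(|E|+1)^6$ choices for the triple $(i,\,S_i\setminus A,\,S'_i\setminus A')$. This triple determines $S_i$ and $S'_i$. These determine $I\oplus J=S_i\oplus S'_i$, hence $E_i$, and hence $I$ and $J$. Summing over $A'$, we find that the path visits $A$ with probability at most $(|E|+1)^6\Lambda^5\nu(A)$.

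A path makes the move between $M$ and $M+e$ at most once, and if it does then it visits $M+e$. By the triangle inequality along the path,
\[
\E|g(I)-g(J)|\leq(|E|+1)^6\Lambda^5\sum_{e\in E}\sum_{M\in\cF_e}\nu(M+e)\,|g(M+e)-g(M)| .
\]
Finally, $\nu(M+e)\,|g(M+e)-g(M)|=|p(M+e)-\lambda'_e\,p(M)|$.
\end{proof}

\end{document}
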